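\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Result 1}
\newtheorem*{maintwo}{Main Result 2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Kotani's theorem, the doubling map and Carleson sets]{A sharp form of Kotani's theorem, the doubling map and Carleson sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

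\begin{abstract}
Let $V$ be a bounded, ergodic, nondeterministic potential on $\Z$, and let $\cZ$ be the set of energies at which its Lyapunov exponent vanishes. By Kotani's theorem, $\cZ$ has zero Lebesgue measure. We show that, apart from a set of Hausdorff dimension zero, $\cZ$ is a countable union of Carleson sets. Conversely, every Carleson set of diameter less than $2$ lies in $\cZ$ for a potential $f(2^nx)$ with $f$ continuous and non-constant, and also for a finitely valued potential of positive entropy. In particular, $\cZ$ always has zero Hausdorff measure for the gauge $t\log(1/t)$, and it can have positive measure for the gauge $t\log^{p}(1/t)$ whenever $p>1$.
\end{abstract}

\maketitle

\section{Introduction}

For a bounded, stationary and ergodic sequence $V=(V_n)_{n\in\Z}$ of real random variables, we consider the Schr\"odinger operator
\[
(Hu)(n)=u(n+1)+u(n-1)+V_nu(n),
\]
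its Lyapunov exponent $L$, and the zero set
\[
\cZ=\{E\in\R: L(E)=0\}.
\]
The potential is nondeterministic if it cannot be recovered from its values on a half-line. A fundamental theorem of Kotani \cite{Ko}, carried over to the lattice by Simon \cite{Si}, says that $\cZ$ then has zero Lebesgue measure. Singular spectrum and quantum transport can both be produced by null sets of energies, so it matters how large $\cZ$ can really be.

In the known examples it is very small. For independent $V_n$ it is empty by Furstenberg's theorem \cite{Fu}, while random polymer models have isolated zeros, which already cause transport \cite{JSS}. The standard test case with infinite memory is the doubling map model $V_n=f(2^nx)$, studied at small coupling in \cite{CS,BS}. Damanik and Killip \cite{DK} showed that it is nondeterministic for every bounded, measurable, non-constant $f$. They deduced that $\cZ$ is null, and recorded the expectation that it is empty. Avila, Damanik and Zhang \cite{ADZ} posed the problem of the size of $\cZ$ for H\"older potentials over hyperbolic systems. They proved that it is discrete for a class of such systems which includes the doubling map, and that it need not be empty. Without a regularity hypothesis, we know of no bound better than Kotani's, even for the doubling map, and of no nondeterministic example in which $\cZ$ is uncountable.

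We close this gap. The answer involves the Carleson sets of function theory \cite{Ca}. These are the compact null sets whose bounded complementary intervals $I$ satisfy $\sum|I|\log(1/|I|)<\infty$.

\begin{main}
For a nondeterministic potential, $\cZ$ is the union of countably many Carleson sets and a set of Hausdorff dimension zero.
\end{main}

\begin{maintwo}
Every Carleson set of diameter less than $2$ is contained in $\cZ$ for a doubling map potential with $f$ continuous and non-constant. It is also contained in $\cZ$ for a finitely valued ergodic potential of positive entropy.
\end{maintwo}

The formal statements are theorems \ref{thm:structure} and \ref{thm:doubling}. Together they identify the measures which may replace Lebesgue measure in the theorems of Kotani and of Damanik and Killip. Among measures that ignore sets of dimension zero, they are exactly those that ignore Carleson sets (theorem \ref{thm:measures}). For the Hausdorff measure with gauge $h$, the criterion is $\int_0 dt/h(t)=\infty$ (theorem \ref{thm:gauge}). Thus Kotani's theorem can be improved by a logarithm and by no higher power of a logarithm. In particular, $\cZ$ can have Hausdorff dimension $1$ in the doubling map model.

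For the first result, we show that $L$ dominates $|F|^2$ for a non-zero bounded holomorphic function $F$. This uses the comparison of entropy with Lyapunov exponents due to Furstenberg \cite{Fu} and Ledrappier \cite{Le}, and Lloyd's observation \cite{Ll} that a complex energy acts like Cauchy noise. For the second, we construct a causal correction which turns any small input sequence into a potential with bounded transfer matrices on a given Carleson set. Its linearization is a noise shaping filter of the kind used in sigma-delta quantization \cite{Gu}. The main work is to control the nonlinear terms for all time.

In \S\ref{s:prelim}, we fix notation. In \S\ref{s:entropy}, we construct $F$, and in \S\ref{s:structure} we prove the first main result. The correction is built in \S\ref{s:filter}. In \S\ref{s:doubling}, we deduce the second main result and the sharp criteria.

\section{Definitions and preliminaries}\label{s:prelim}

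We write $|\cdot|$ for Lebesgue measure, $\C_+$ for the upper half-plane and $\T$ for the unit circle. For $w\in\C_+$, let
\[
P_w(t)=\frac{\im w}{\pi|t-w|^2},\qquad t\in\R,
\]
be the Poisson kernel. We recall that $P_w*P_{iy}=P_{w+iy}$, that $\int\log|t-s|\,P_w(t)\,dt=\log|w-s|$ for $s\in\R$, and that a M\"obius automorphism $M$ of $\C_+$ pushes the density $P_w$ forward to $P_{M(w)}$.

\subsection{Ergodic potentials}
For a real sequence $V$, $z\in\C$ and $m\le n$, the transfer matrices are
\[
A_{m,n}(z)=\begin{pmatrix}z-V_n&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}z-V_m&-1\\1&0\end{pmatrix}.
\]
Reversing the order of $V_m,\dots,V_n$ replaces this matrix by $DA_{m,n}^{\mathsf T}D$, where $D=\operatorname{diag}(1,-1)$, and so does not change its norm.

An \emph{ergodic potential} is a bounded, stationary, ergodic sequence of real random variables. Its Lyapunov exponent is $L(z)=\lim_n n^{-1}\E\log\|A_{1,n}(z)\|\ge0$.

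\begin{definition}
An ergodic potential is \emph{nondeterministic} if $V_0$ is not almost surely a measurable function of $(V_n)_{n<0}$, or is not almost surely a measurable function of $(V_n)_{n>0}$.
\end{definition}

The reflection $n\mapsto-n$ preserves $L$, so in proofs we may assume the first alternative. A finitely valued potential is nondeterministic precisely when it has positive entropy.

If $f:\R/\Z\to\R$ is bounded and measurable and $x$ is uniformly distributed, then $f(2^nx)$, $n\geq0$, extends to an ergodic potential, which we call a \emph{doubling map potential}. It is nondeterministic unless $f$ is almost everywhere constant \cite{DK}. Indeed, if $V_0$ is a function of $(V_n)_{n>0}$, then it is a function of $(V_n)_{n>k}$ for every $k$, and Kolmogorov's zero-one law applies to the binary digits of $x$.

We use two standard facts, for which see \cite{CrS,Da}. The first is the Thouless formula
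\begin{equation}\label{eq:thouless}
L(z)=\int\log|z-t|\,dN(t),\qquad z\in\C,
\end{equation}
where the density of states $N$ is a compactly supported probability measure on $\R$. It shows that $\cZ$ is bounded, that $L(E+iy)\to L(E)$ as $y\downarrow0$ for every real $E$, and that
\begin{equation}\label{eq:poisson}
L(z)=\int L(t)P_z(t)\,dt,\qquad z\in\C_+.
\end{equation}
The second concerns the Weyl functions $m_n(z)=\langle\delta_n,(H_n-z)^{-1}\delta_n\rangle$, where $H_n$ is the restriction of $H$ to $\ell^2(\{n,n+1,\dots\})$. They are holomorphic self-maps of $\C_+$, and
\begin{equation}\label{eq:weyl}
m_n=\frac1{V_n-z-m_{n+1}},\qquad \E\log|m_n(z)|=-L(z).
\end{equation}
Since $|m_{n+1}|\le1/\im z$, for fixed $z$ the values $m_n(z)$ lie in a non-random compact subset of $\C_+$.

\subsection{Carleson sets}
\begin{definition}
A compact set $S\subset\R$ is a \emph{Carleson set} if $|S|=0$ and $\sum_I|I|\log(1/|I|)<\infty$, where $I$ runs over the bounded components of $\R\setminus S$.
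\end{definition}

Let $S^t$ be the closed $t$-neighbourhood of a non-empty compact set $S$. Since $|S^t|=|S|+2t+\sum_I\min(|I|,2t)$, the set $S$ is a Carleson set if and only if
\begin{equation}\label{eq:carleson}
\int_0^1|S^t|\,\frac{dt}t=\int_{S^1}\log\frac1{\dist(x,S)}\,dx<\infty.
\end{equation}
In particular, closed subsets and finite unions of Carleson sets are Carleson sets.

\section{A holomorphic minorant for the Lyapunov exponent}\label{s:entropy}

The following is a nonlinear counterpart of the Szeg\H o--Kolmogorov theorem, which says that the spectral density of a linearly unpredictable process has an integrable logarithm.

\begin{theorem}\label{thm:minorant}
Let $V$ be a nondeterministic ergodic potential. There is a bounded holomorphic function $F\not\equiv0$ on $\C_+$ with $|F|^2\le L$. Consequently, $\log L$ is locally integrable on $\R$.
\end{theorem}

\begin{proof}
Let $\cF_n$ be the $\sigma$-algebra generated by $(V_k)_{k\le n}$. Fix $z=E+iy\in\C_+$, and define random probability densities on $\R$ by
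\[
p_n=\E[P_{m_n(z)}\mid\cF_{n-1}],\qquad \tilde p=\E[P_{m_0(z)}\mid\cF_0].
\]
They lie between two non-random positive multiples of $(1+t^2)^{-1}$, so all the integrals below converge absolutely. Write $\Ent(p)=-\int p\log p$.

The M\"obius map $M(t)=1/(V_0-E-t)$ is $\cF_0$-measurable, and $m_0=M(m_1+iy)$ by \eqref{eq:weyl}. Hence $\tilde p$ is the image of $p_1*P_{iy}$ under $M$. Since $M'=M^2$, a change of variables gives
\[
\Ent(\tilde p)=\Ent(p_1*P_{iy})+2\int\log|t|\,\tilde p(t)\,dt .
\]
The last term has expectation $2\E\log|m_0|=-2L(z)$. Entropy is concave and translation invariant, so $\Ent(p_1*P_{iy})\ge\Ent(p_1)$. By stationarity, it follows that $\E\Ent(\tilde p)\ge\E\Ent(p_0)-2L(z)$. As $\E[\tilde p\mid\cF_{-1}]=p_0$, we obtain
\[
\E\int\tilde p\log\frac{\tilde p}{p_0}=\E\Ent(p_0)-\E\Ent(\tilde p)\le2L(z).
\]
Pinsker's inequality now gives
\begin{equation}\label{eq:pinsker}
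\E\|\tilde p-p_0\|_{L^1}^2\le4L(z).
\end{equation}

Let $\xi=V_0-\E[V_0\mid\cF_{-1}]$ and $\sigma^2=\E\xi^2$, which is positive by hypothesis. Define
\[
F(z)=\frac1{2\sigma}\,\E\,\frac{\xi}{m_0(z)+i}.
\]
This function is holomorphic and bounded on $\C_+$. We have $(w+i)^{-1}=\int(t+i)^{-1}P_w(t)\,dt$. Since $\xi$ is $\cF_0$-measurable and $\E[\xi\mid\cF_{-1}]=0$,
\[
F(z)=\frac1{2\sigma}\,\E\Big[\xi\int\frac{\tilde p(t)-p_0(t)}{t+i}\,dt\Big].
\]
Thus $|F(z)|^2\le L(z)$ by \eqref{eq:pinsker} and the Cauchy--Schwarz inequality.

As $z\to\infty$, we have $m_0(z)=-z^{-1}-V_0z^{-2}+O(z^{-3})$ uniformly. Since $\E\xi=0$ and $\E\,\xi V_0=\sigma^2$, this gives $F(z)=-\frac\sigma2z^{-2}+O(z^{-3})$. Hence $F\not\equiv0$.

A non-zero bounded holomorphic function on $\C_+$ has boundary values almost everywhere, and the logarithm of their modulus is locally integrable \cite[Chapter II]{Ga}. Letting $y\downarrow0$, we have $L(E)\ge|F(E+i0)|^2$ for almost every $E$. Since $L$ is locally bounded above, the last assertion follows.
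\end{proof}

\section{The structure of the zero set}\label{s:structure}

\begin{theorem}\label{thm:structure}
Let $V$ be a nondeterministic ergodic potential. There are Carleson sets $S_1,S_2,\ldots\subset\cZ$ such that $\cZ\setminus\bigcup_jS_j$ has Hausdorff dimension zero. If the distribution function of $N$ is H\"older continuous, then $\cZ$ itself is a Carleson set.
\end{theorem}

We recognise the sets $S_j$ by the following lemma.

\begin{lemma}\label{lem:criterion}
Let $V$ be nondeterministic and let $S\subset\R$ be compact. Suppose that there are $C,\alpha>0$ with $L(E+iy)\le Cy^\alpha$ for all $E\in S$ and $0<y\le1$. Then $S$ is a Carleson set contained in $\cZ$.
\end{lemma}

\begin{proof}
Letting $y\downarrow0$ gives $S\subset\cZ$, so $|S|=0$ by theorem \ref{thm:minorant}. Let $I$ be a bounded component of $\R\setminus S$ of length $\ell\le1$, and let $E\in S$ be one of its endpoints. On $I$ we have $P_{E+i\ell}\ge1/(2\pi\ell)$. By \eqref{eq:poisson} and $L\ge0$,
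\[
\frac1\ell\int_IL\le2\pi L(E+i\ell)\le2\pi C\ell^\alpha .
\]
Jensen's inequality yields
\[
\alpha\ell\log\frac1\ell\le\ell\log(2\pi C)+\int_I\log\frac1L .
\]
The right hand side is summable over $I$ by theorem \ref{thm:minorant}. Only finitely many bounded components have length greater than $1$, so $S$ is a Carleson set.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:structure}]
Let $S_j$ be the closure of
\[
\cZ_j=\{E\in\cZ: N([E-s,E+s])\le js^{1/j}\text{ for all }s>0\}.
\]
For $E\in\cZ_j$ we have $L(E)=0$, so \eqref{eq:thouless} gives
\begin{align*}
L(E+iy)&=\frac12\int\log\Big(1+\frac{y^2}{(t-E)^2}\Big)dN(t)\\
&=\int_0^\infty N([E-s,E+s])\frac{y^2\,ds}{s(s^2+y^2)}\le C_jy^{1/j}.
\end{align*}
This bound extends to $E\in S_j$ because $L$ is continuous on $\C_+$. By lemma \ref{lem:criterion}, $S_j$ is a Carleson subset of $\cZ$. In the H\"older case, $\cZ=\cZ_j$ for some $j$, and so $\cZ=S_j$.

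Let $Y=\cZ\setminus\bigcup_jS_j$. For each $j$, every $E\in Y$ is the centre of an interval of some radius $s$ and of $N$-measure greater than $js^{1/j}$. By the Vitali covering lemma, there are disjoint intervals of this kind, with radii $s_k$, whose fivefold enlargements cover $Y$. They satisfy $\sum_ks_k^{1/j}\le1/j$. Hence $\sum_ks_k^\alpha\le1/j$ whenever $\alpha\ge1/j$. Letting $j\to\infty$, we see that $Y$ has zero $\alpha$-dimensional Hausdorff measure for every $\alpha>0$.
\end{proof}

\section{Potentials which are transparent on a Carleson set}\label{s:filter}

\begin{theorem}\label{thm:filter}
Let $S\subset(0,2)$ be a non-empty Carleson set. There is $B<\infty$ with the following property. For every sufficiently small $\delta>0$, with $\epsilon=\delta^2$, there is a function $\Psi:[-\epsilon,\epsilon]^{\mathbb N}\to[-\delta,\delta]$, continuous in the product topology, such that for every $q\in[-\epsilon,\epsilon]^\Z$ the sequence
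\begin{equation}\label{eq:output}
V_n=q_n+\Psi(q_{n-1},q_{n-2},\dots)
\end{equation}
satisfies $\|A_{m,n}(E)\|\le B$ for all $m\le n$ and all $E\in S$.
\end{theorem}

We first describe the strategy. The ratios $r_n=u(n)/u(n-1)$ of a solution of $Hu=zu$ obey $r_{n+1}=z-V_n-1/r_n$. If we put $z=\zeta+\zeta^{-1}$, $\eta=\zeta^2$ and $r_n=\zeta+x_n$, this becomes
\begin{equation}\label{eq:riccati}
x_{n+1}=\frac{x_n}{\eta(1+\zeta^{-1}x_n)}-V_n .
\end{equation}
We want $x_n$ to stay small when $z\in S$. We run two versions of \eqref{eq:riccati}, one for a function of $\eta$ holomorphic in a region slightly larger than the unit disc, and one for a function holomorphic outside the disc. The regions overlap, and on the overlap the recursion is contracting, so the two functions stay close. A Liouville argument then forces both to be small.

Throughout this section, $C$, $c$ and the implied constants are positive and depend only on $S$. Square roots are principal.

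\subsection{Auxiliary functions}
Let
\[
K=\{e^{\pm2i\theta}:0<\theta<\pi/2,\ 2\cos\theta\in S\},\qquad d=d(\eta)=\min\{1,\dist(\eta,K)\}.
\]
The compact set $K\subset\T$ has zero length and does not meet $\R$. The map $\theta\mapsto2\cos\theta$ is bi-Lipschitz on compact subintervals of $(0,\pi/2)$, so \eqref{eq:carleson} shows that $\log d$ is integrable on $\T$. We fix $d_0\in(0,1)$ such that $\{d\le d_0\}$ does not meet $\R$. On $\C\setminus K$, let
\[
\tau(\eta)=\frac{|\eta|-1}{d(\eta)^2},\qquad \Omega=\{\tau<1/8\}.
\]
The open set $\Omega$ contains the open unit disc and $\T\setminus K$. We call a function $f$ \emph{real} if $f(\bar\eta)=\overline{f(\eta)}$. The next lemma adapts a classical construction of functions vanishing on a Carleson set; see \cite{Ca,HKZ}.

\begin{lemma}\label{lem:g}
There is a real, bounded, zero-free holomorphic function $g$ on $\Omega$ such that $g(0)=1$, and $|g(\eta)|\le Cd^8$ whenever $\eta\in\Omega$ and $|\eta|\ge1-d/8$.
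\end{lemma}

\begin{proof}
By the Vitali covering lemma, there are points $\xi_j\in\T\setminus K$ such that, with $\ell_j=d(\xi_j)$, the discs $D(\xi_j,\ell_j/10)$ are disjoint and the discs $D(\xi_j,\ell_j/2)$ cover $\T\setminus K$. The weights $w_j=\ell_j\log(2/\ell_j)$ satisfy $\sum_jw_j\le5\int_\T\log(3/d)<\infty$.

Let $a_j=(1+\ell_j)\xi_j$. We claim that $|a_j-\eta|\ge d/4$ for $\eta\in\Omega$. If not, then $d<2\ell_j+d/4$, so $\ell_j>3d/8$. This gives $|a_j-\eta|\ge\ell_j-d^2/8>d/4$, a contradiction. Therefore
\[
G(\eta)=\sum_j\frac{w_j\xi_j}{a_j-\eta}
\]
is holomorphic on $\Omega$. Moreover,
\[
\re\frac{\xi_j}{a_j-\eta}=\frac{1+\ell_j-\re(\eta\bar\xi_j)}{|a_j-\eta|^2}\ge\frac{\ell_j-d^2/8}{|a_j-\eta|^2}\ge\frac{\ell_j}{|a_j-\eta|^2}-2,
\]
so $\re G\ge-C$.

If also $|\eta|\ge1-d/8$, then $\eta/|\eta|$ is within $d/8$ of $\eta$ and lies in some $D(\xi_j,\ell_j/2)$. For this $j$ we have $d/2\le\ell_j\le3d$ and $|a_j-\eta|\le2\ell_j$. Hence $\re G(\eta)\ge\frac14\log(1/d)-C$. The function $g_0=e^{-32G}$ therefore satisfies both bounds, and we take $g(\eta)=g_0(\eta)\overline{g_0(\bar\eta)}/|g_0(0)|^2$.
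\end{proof}

Choose $R>1$ with $[-R,0]\subset\Omega$, and then $0<\kappa\le1/64$ with $1+4\kappa<R$. The two regions and their overlap are the following subsets of $\C\setminus K$:
\[
U=\{\tau<4\kappa\},\qquad U^*=\{\tau>\kappa\},\qquad W=U\cap U^* .
\]
For $\xi\in\T\setminus K$, the point $(1+2\kappa d(\xi)^2)\xi$ lies in $W$. Thus $K\subset\overline W$.

The coefficient $\zeta^{-1}=\eta^{-1/2}$ in \eqref{eq:riccati} is not single valued on $U$ or on $U^*$. We replace it by functions that are.

\begin{lemma}\label{lem:b}
There are real, bounded holomorphic functions $b$ on $U$ and $b^*$ on $U^*$ such that
\[
|b-\eta^{-1/2}|+|b^*-\eta^{-1/2}|\le Cd^8\quad\text{on }W\cap\{d\le d_0\}.
\]
In particular, $|b-b^*|+|g|\le Cd^8$ on all of $W$.
\end{lemma}

\begin{proof}
Define
\[
b(\eta)=\frac1\pi\int_0^R\frac{1-g(\eta)/g(-t)}{\eta+t}\,\frac{dt}{\sqrt t}+\frac1\pi\int_R^\infty\frac{1}{\eta+t}\,\frac{dt}{\sqrt t}.
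\]
The singularity at $\eta=-t$ in the first integrand is removable, so $b$ is real and holomorphic on $\Omega\cap\{|\eta|<R\}$. This set contains $\overline U\setminus K$. Off the negative axis, $\eta^{-1/2}=\frac1\pi\int_0^\infty(\eta+t)^{-1}t^{-1/2}\,dt$, and so
\[
b(\eta)-\eta^{-1/2}=-\frac{g(\eta)}\pi\int_0^R\frac{dt}{g(-t)(\eta+t)\sqrt t}.
\]
This is $O(|g(\eta)|)$ away from the real axis. Hence $b$ is bounded on $U$, and the estimate for $b$ follows from lemma \ref{lem:g}.

Let $b^*(\eta)=b(1/\eta)/\eta$. For $\eta\in W$ we have $0<1-|1/\eta|\le d/16$ and $|\eta-1/\bar\eta|\le d/8$. Therefore $7d/8\le d(1/\eta)\le9d/8$, and lemma \ref{lem:g} gives $|g(1/\eta)|\le Cd^8$. The estimate for $b^*$ follows.
\end{proof}

\begin{lemma}\label{lem:liouville}
Let $f$ and $f^*$ be bounded holomorphic functions on $U$ and $U^*$ respectively. Suppose that $f(0)=0$ and $|f-f^*|\le Md^2$ on $W$. Then $|f|\le CM$ on $U$ and $|f^*|\le CM$ on $U^*$.
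\end{lemma}

\begin{proof}
Let $\chi=\chi_0(\tau/\kappa)$, where $\chi_0$ is $1$ on $(-\infty,2]$, is $0$ on $[3,\infty)$, and is linear in between. Then $\chi$ is locally Lipschitz on $\C\setminus K$, its gradient vanishes off $W$, and $|\nabla\chi|\le Cd^{-2}$.

The function $u=\chi f+(1-\chi)f^*$ is bounded on $\C\setminus K$. There, $\bar\partial u=(f-f^*)\bar\partial\chi$ is bounded by $CM$ and vanishes for $|\eta|>2$. The Cauchy transform $v=(\pi\eta)^{-1}*\bar\partial u$ is thus continuous, $|v|\le CM$, and $u-v$ is bounded and holomorphic on $\C\setminus K$.

By Painlev\'e's theorem, a compact set of zero length is removable for bounded holomorphic functions. So $u-v$ is constant, and $u(0)=0$ gives $|u|\le CM$. Finally, $f$ and $f^*$ differ from $u$ by at most $M$ on their domains.
\end{proof}

\subsection{Construction of the potential}
Let $\delta$ be small, so that in particular $\delta|b|\le1/2$ and $\delta|b^*|\le1/2$. We call $q\in[-\epsilon,\epsilon]^\Z$ an \emph{input} if there is $n_0$ with $q_n=0$ for all $n<n_0$. Given an input, we define functions $\varphi_n$ on $U$, functions $\psi_n$ on $U^*$ and numbers $V_n$ by setting $\varphi_n=\psi_n=0$ for $n\le n_0$, and
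\begin{align}
V_n&=q_n+\varphi_n'(0),\notag\\
\varphi_{n+1}&=\frac{\varphi_n}{\eta(1+b\varphi_n)}-V_n+q_ng,\label{eq:recursion}\\
\psi_{n+1}&=\frac{\psi_n}{\eta(1+b^*\psi_n)}-V_n.\notag
\end{align}
The result does not depend on the choice of $n_0$.

Suppose that $\varphi_n$ and $\psi_n$ are real, holomorphic and bounded by $\delta$, and that $\varphi_n(0)=0$. By the Schwarz lemma, $|\varphi_n/\eta|\le\delta$, so $V_n\in[-2\delta,2\delta]$. Then $\varphi_{n+1}$ and $\psi_{n+1}$ are real, bounded and holomorphic, with $\varphi_{n+1}(0)=0$ and $|\psi_{n+1}|\le4\delta$. On $W$, the difference $J_n=\psi_n-\varphi_n$ satisfies
\begin{equation}\label{eq:J}
J_{n+1}=Q_nJ_n+R_n,
\end{equation}
where
\[
Q_n=\frac1{\eta(1+b\varphi_n)(1+b^*\psi_n)},\qquad R_n=Q_n(b-b^*)\varphi_n\psi_n-q_ng .
\]
By lemma \ref{lem:b}, $|R_n|\le C\delta^2d^8$.

\begin{lemma}\label{lem:stable}
If $\delta$ is sufficiently small, then for every input and every $n$,
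\begin{equation}\label{eq:boot}
|\varphi_n|\le\delta\text{ on }U,\qquad|\psi_n|\le\delta\text{ on }U^*,\qquad|J_n|\le\delta d^6\text{ on }W,
\end{equation}
and for every $t\ge1$,
\begin{equation}\label{eq:product}
|Q_nQ_{n-1}\cdots Q_{n-t+1}|\le Ce^{-cd^2t}\quad\text{on }W.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:boot} are trivial for $n\le n_0$. Assume that they hold at all times $l\le n$. We prove \eqref{eq:product} at time $n$, and then \eqref{eq:boot} at time $n+1$.

Let $\eta\in W$. If $d>d_0$, then $|\eta|\ge1+\kappa d_0^2$. For small $\delta$, this gives $|Q_l|\le e^{-c}$ for all $l\le n$, and \eqref{eq:product} follows.

Now let $d\le d_0$. Individual factors $|Q_l|$ may exceed $1$, and we show that the excess telescopes. By symmetry we may assume that $\im\eta>0$. Let $\zeta=\eta^{1/2}$, $z=\zeta+\zeta^{-1}$ and $r_l=\zeta+\psi_l(\eta)$. There are $c_1,c_2>0$, depending only on $S$, with
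\[
\im\zeta\ge c_1,\qquad\im z=(1-|\eta|^{-1})\im\zeta\ge c_2d^2 .
\]
For $l\le n+1$ we have $|\psi_l|\le4\delta$, so $c_1/2\le\im r_l\le2$ when $\delta$ is small. Comparing \eqref{eq:recursion} with \eqref{eq:riccati} and using lemma \ref{lem:b}, we find
\[
r_{l+1}=z-V_l-\frac1{r_l}+O(\delta^2d^8),\qquad l\le n.
\]
Since $V_l$ is real, $\im r_{l+1}\ge|r_l|^{-2}\im r_l+c_2d^2/2$ for small $\delta$. Hence
\[
|r_l|^{-2}\le\frac{\im r_{l+1}}{\im r_l}\Big(1-\frac{c_2d^2}4\Big).
\]
By lemma \ref{lem:b} and the bound on $J_l$, both $\zeta(1+b\varphi_l)$ and $\zeta(1+b^*\psi_l)$ equal $r_l+O(\delta d^6)$. So $Q_l=r_l^{-2}(1+O(\delta d^6))$, and for small $\delta$,
\[
|Q_l|\le\frac{\im r_{l+1}}{\im r_l}\,e^{-c_2d^2/8}.
\]
Multiplying these inequalities proves \eqref{eq:product}. None of the constants or smallness conditions depends on $n$.

Iterating \eqref{eq:J}, we now have
\[
|J_{n+1}|\le C\delta^2d^8\sum_{t\ge0}e^{-cd^2t}\le C\delta^2d^6\quad\text{on }W.
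\]
Lemma \ref{lem:liouville} gives $|\varphi_{n+1}|\le C\delta^2$ and $|\psi_{n+1}|\le C\delta^2$. If $C\delta\le1$, then \eqref{eq:boot} holds at time $n+1$.
\end{proof}

\begin{lemma}\label{lem:bounded}
There is $B$, depending only on $S$, such that for small $\delta$ and every input, $\|A_{m,n}(E)\|\le B$ for all $m\le n$ and $E\in S$.
\end{lemma}

\begin{proof}
Write $E=2\cos\theta$ with $0<\theta<\pi/2$, and let $\zeta=e^{i\theta}$. Choose $\eta_k\in W$ with $\eta_k\to\zeta^2$. Then $b^*(\eta_k)\to\zeta^{-1}$ by lemma \ref{lem:b}. By induction on $n$, the values $\psi_n(\eta_k)$ converge to numbers $x_n$ which solve \eqref{eq:riccati} exactly and satisfy $|x_n|\le\delta$. So $r_n=\zeta+x_n$ obeys
\[
r_{n+1}=E-V_n-1/r_n,\qquad c\le\im r_n\le|r_n|\le2.
\]
Define $u$ by $u(0)=1$ and $u(n)=r_nu(n-1)$ for all $n$. Both $u$ and $\bar u$ solve $Hu=Eu$, and so $A_{m,n}(E)=Y_{n+1}Y_m^{-1}$, where
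\[
Y_n=\begin{pmatrix}u(n)&\overline{u(n)}\\u(n-1)&\overline{u(n-1)}\end{pmatrix}.
\]
The determinant $\det Y_n=2i|u(n-1)|^2\im r_n$ is independent of $n$, so it equals $2i\im r_1$. It follows that $|u(n)|\le C$ and $|\det Y_n|\ge c$. Thus $Y_n$ and $Y_n^{-1}$ are uniformly bounded.
\end{proof}

\subsection{Dependence on the remote past}
Let $q$ and $\tilde q$ be two inputs, and mark the objects built from $\tilde q$ with a tilde. Put
\[
\Delta_n=\sup_U|\varphi_n-\tilde\varphi_n|+\sup_{U^*}|\psi_n-\tilde\psi_n|\le4\delta .
\]

\begin{lemma}\label{lem:memory}
For every $n$,
\[
\Delta_{n+1}\le C\sum_{t\ge0}\frac{\delta\Delta_{n-t}+|q_{n-t}-\tilde q_{n-t}|}{(1+t)^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:J},
\[
J_{n+1}-\tilde J_{n+1}=Q_n(J_n-\tilde J_n)+(Q_n-\tilde Q_n)\tilde J_n+R_n-\tilde R_n .
\]
On $W$ we have $|Q_n-\tilde Q_n|\le C\Delta_n$, $|\tilde J_n|\le\delta d^6$ and $|R_n-\tilde R_n|\le Cd^8(\delta\Delta_n+|q_n-\tilde q_n|)$. Iterating and using \eqref{eq:product},
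\[
|J_{n+1}-\tilde J_{n+1}|\le Cd^2\sum_{t\ge0}d^4e^{-cd^2t}\big(\delta\Delta_{n-t}+|q_{n-t}-\tilde q_{n-t}|\big).
\]
Since $d^4e^{-cd^2t}\le C(1+t)^{-2}$, it remains to apply lemma \ref{lem:liouville} to $\varphi_{n+1}-\tilde\varphi_{n+1}$ and $\psi_{n+1}-\tilde\psi_{n+1}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:filter}]
Let $\omega_T$ be the supremum of $\Delta_n$ over all pairs of inputs which agree at times $n-T,\dots,n-1$. It does not depend on $n$, and it decreases to a limit $\omega$ as $T\to\infty$. Splitting the sum in lemma \ref{lem:memory} at $t=T$ gives
\[
\omega_{2T+1}\le C\delta\,\omega_T+C/T.
\]
Thus $\omega\le C\delta\omega$, and $\omega=0$ when $\delta$ is small.

Let $\Psi_T(q_{-1},q_{-2},\dots)$ be the value of $\varphi_0'(0)$ obtained after replacing $q_n$ by $0$ for $n<-T$. By lemma \ref{lem:memory}, it is a continuous function of $q_{-1},\dots,q_{-T}$. The Schwarz lemma gives $|\Psi_T|\le\delta$, and $|\Psi_T-\Psi_{T'}|\le\omega_T$ for $T'\ge T$. So $\Psi_T$ converges uniformly to a continuous function $\Psi$.

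For an input, \eqref{eq:output} is the sequence defined by \eqref{eq:recursion}, and lemma \ref{lem:bounded} applies. Inputs are dense in $[-\epsilon,\epsilon]^\Z$, and each $A_{m,n}(E)$ depends continuously on $q$. The bound therefore holds for every $q$.
\end{proof}

\section{The doubling map and finitely valued potentials}\label{s:doubling}

\begin{theorem}\label{thm:doubling}
Let $S\subset\R$ be a non-empty compact set of diameter less than $2$. Call an ergodic potential \emph{transparent on $S$} if there is a constant $B$ such that, almost surely, $\|A_{m,n}(E)\|\le B$ for all $m\le n$ and $E\in S$. This implies $S\subset\cZ$. The following are equivalent:

(a) $S$ is a Carleson set;

(b) some doubling map potential, with $f$ continuous and non-constant, is transparent on $S$;

(c) some finitely valued ergodic potential of positive entropy is transparent on $S$;

(d) some nondeterministic ergodic potential is transparent on $S$.
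\end{theorem}

\begin{proof}
Assume (a). Adding a constant to the potential translates the energy, so we may suppose that $S\subset(0,2)$. Take $B$, $\delta<1/2$, $\epsilon$ and $\Psi$ from theorem \ref{thm:filter}.

For (b), define the continuous function
\[
f(x)=\epsilon\cos2\pi x+\Psi(\epsilon\cos4\pi x,\ \epsilon\cos8\pi x,\ \dots).
\]
It is not constant, since $f(0)-f(1/2)=2\epsilon$. Given $x$, let $q_{-n}=\epsilon\cos(2\pi2^nx)$ for $n\ge0$, and let $q_n=0$ for $n>0$. Then \eqref{eq:output} gives $V_{-n}=f(2^nx)$ for $n\ge0$. Reversal preserves the norms of transfer matrices, so those of $(f(2^nx))_{n\ge0}$ are bounded by $B$ on $S$, for every $x$. By stationarity, the two-sided extension is transparent on $S$.

For (c), let $X$ be the set of all two-sided sequences with values in the finite set $\epsilon\Z\cap[-1,1]$ whose transfer matrices are all bounded by $B$ on $S$. It is closed and shift invariant. Take $q_n=0$ for $n<0$, so that $V_n=0$ for $n<0$. Whatever the earlier choices, at each time $n\ge0$ at least two values of $q_n\in[-\epsilon,\epsilon]$ make \eqref{eq:output} a multiple of $\epsilon$, and they give different values of $V_n$. So $X$ has at least $2^n$ words of length $n$. By the variational principle, it carries an ergodic measure of positive entropy.

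Each of (b) and (c) implies (d). Finally, assume (d), and let $E\in S$. Expanding $A_{1,n}(E+iy)$ in powers of $y$ gives
\[
\|A_{1,n}(E+iy)\|\le\sum_{k=0}^n\binom nky^kB^{k+1}=B(1+By)^n.
\]
So $L(E+iy)\le By$, and (a) follows from lemma \ref{lem:criterion}.
\end{proof}

\subsection{The size of the zero set}

\begin{theorem}\label{thm:measures}
Let $\mu$ be a Borel measure on $\R$, not necessarily $\sigma$-finite, which vanishes on all Borel sets of Hausdorff dimension zero. The following are equivalent:

(a) $\mu$ vanishes on every Carleson set;

(b) $\mu(\cZ)=0$ for every nondeterministic ergodic potential;

(c) $\mu(\cZ)=0$ for every doubling map potential with $f$ continuous and non-constant;

(d) $\mu(\cZ)=0$ for every finitely valued ergodic potential of positive entropy.
\end{theorem}

\begin{proof}
By theorem \ref{thm:structure}, (a) implies (b), which contains (c) and (d). If (a) fails, then $\mu(S)>0$ for some Carleson set $S$ contained in an interval of length $1$. By theorem \ref{thm:doubling}, both (c) and (d) fail.
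\end{proof}

By a \emph{gauge} we mean a continuous, strictly increasing function $h:(0,1]\to(0,\infty)$ such that $h(t)/t$ is non-increasing and $h(t)=O(t^\alpha)$ for some $\alpha>0$. We write $\cH^h$ for the corresponding Hausdorff measure. The criterion below for $\cH^h$ to vanish on Carleson sets is classical (compare \cite{Ca}), and we include its short proof.

\begin{theorem}\label{thm:gauge}
Let $h$ be a gauge.

(1) If $\int_0^1dt/h(t)=\infty$, then $\cH^h(\cZ)=0$ for every nondeterministic ergodic potential.

(2) If $\int_0^1dt/h(t)<\infty$, then $\cH^h(\cZ)>0$ for some doubling map potential with $f$ continuous and non-constant, and for some finitely valued ergodic potential of positive entropy.
\end{theorem}

\begin{proof}
The measure $\cH^h$ vanishes on sets of dimension zero, so theorem \ref{thm:measures} applies to it.

A non-empty compact set $S$ can be covered by at most $2|S^t|/t$ intervals of length $t$. So if $\cH^h(S)>0$, there is $c>0$ with $|S^t|/t\ge c/h(t)$ for all small $t$. In case (1), such a set violates \eqref{eq:carleson}. This proves (1).

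In case (2), normalise so that $h(1)=1$, and define $\ell_n$ by $h(\ell_n)=2^{-n}$. Since $h(\ell_n/2)\ge h(\ell_n)/2$, we have $\ell_{n+1}\le\ell_n/2$. Starting from $[0,1]$, replace each interval of length $\ell_n$ by its two end subintervals of length $\ell_{n+1}$, and let $S$ be the limit set. For $\ell_{n+1}\le t\le\ell_n$,
\[
|S^t|\le3t\cdot2^{n+1}\le6t/h(t),
\]
so $S$ is a Carleson set by \eqref{eq:carleson}. An interval of such a length $t$ meets at most three intervals of generation $n$. Its mass for the natural probability measure on $S$ is therefore at most $3\cdot2^{-n}\le6h(t)$. By the mass distribution principle, $\cH^h(S)>0$.
\end{proof}

For a gauge equal to $t\log^p(1/t)$ near $0$, with $p\ge0$, case (1) holds exactly when $p\le1$. The case $p=0$ is Kotani's theorem.

\subsection{Some final comments}

\begin{remark}
Continuity of $f$ in theorem \ref{thm:doubling} cannot be strengthened to H\"older continuity when $S$ is infinite. Such an $S$ contains one of its accumulation points, whereas $\cZ$ is discrete for non-constant H\"older $f$ by \cite{ADZ}.
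\end{remark}

\begin{remark}
Condition (a) of theorem \ref{thm:measures} is familiar in another setting. For finite singular measures on the circle, it is the criterion of Korenblum \cite{Kor} and Roberts \cite{Ro} for the associated singular inner function to be cyclic in the Bergman space.
\end{remark}

\begin{remark}
Our results determine how large $\cZ$ can be, but they do not list the sets which occur as $\cZ$. We prove $S\subset\cZ$ rather than equality, and we do not decide whether the set of dimension zero in theorem \ref{thm:structure} can be dispensed with. The bound on the diameter in theorem \ref{thm:doubling} arises because $E$ and $-E$ correspond to the same points of $K$. It has no effect on theorems \ref{thm:measures} and \ref{thm:gauge}.
\end{remark}

\end{document}
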